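\documentclass{amsart}
\usepackage{amssymb, amsmath}

\title[Dynamical Manin--Mumford for non-polarized plane maps]{The dynamical Manin--Mumford problem for a family of non-polarized plane maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\h}{\hat{h}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
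\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{abstract}
The dynamical Manin--Mumford problem asks which subvarieties carry a dense set of preperiodic points of a given endomorphism. We solve it over $\Qbar$ for the plane maps $(x,y)\mapsto(y,F(x,y))$, where the Newton polygon of $F$ at infinity is the segment joining $x^e$ to $y^d$, with $d<e<d^2$ and $d\nmid e$. A curve containing infinitely many preperiodic points of such a map is preperiodic. These maps are not polarized, are not invertible, and preserve no fibration. The theorem is deduced from a lower bound for heights of Bogomolov type.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a dominant endomorphism of an algebraic surface over $\Qbar$, and let $C$ be an irreducible curve on that surface. One would like to know when $C$ can contain infinitely many preperiodic points of $f$. For multiplication by an integer on an abelian surface, the answer is a theorem of Raynaud \cite{raynaud}. Zhang \cite{zhang} conjectured that $C$ must be preperiodic whenever $f$ is polarized, and this was later amended to allow for examples coming from complex multiplication \cite{gtz}. Dujardin and Favre \cite{df} posed the problem for arbitrary dominant endomorphisms.

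The known results may be sorted by the first dynamical degree $\lambda_1$ and the topological degree $\lambda_2$ of $f$, which satisfy $1\leq\lambda_2\leq\lambda_1^2$. Polarized maps have $\lambda_2=\lambda_1^2$. Here Ghioca, Nguyen, and Ye \cite{gny} treated split maps of $\PP^1\times\PP^1$, and Dujardin, Favre, and Ruggiero \cite{dfr} treated regular polynomial maps of the plane, under a condition on the points of $C$ at infinity; see also \cite{gt} for sufficiently general maps. At the other extreme, $\lambda_2=1$, Gauthier and Zhang \cite{gz} have recently proved the conjecture made in \cite{df} for polynomial automorphisms of the plane. In the range $\lambda_1<\lambda_2<\lambda_1^2$, the only results we know of concern maps which come from a group or preserve a fibration. We solve the problem for a family of maps in this range which preserve no fibration, with no genericity assumption on the coefficients.

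Fix integers $d$ and $e$, and a polynomial $F$, satisfying
\begin{equation}\label{eq:hyp}
d<e<d^2,\qquad d\nmid e,\qquad F(x,y)=\sum_{di+ej\leq de}c_{ij}x^iy^j,\qquad c_{0d}\,c_{e0}\neq 0.
\end{equation}

\begin{theorem}\label{th:main}
Let $F\in\Qbar[x,y]$ satisfy \eqref{eq:hyp}, and let $f(x,y)=(y,F(x,y))$. If an irreducible curve $C\subseteq\AA^2$ contains infinitely many preperiodic points of $f$, then $C$ is preperiodic under $f$.
\end{theorem}

The orbits of $f$ are the solutions of the recurrence $y_{n+2}=F(y_n,y_{n+1})$, and we will see that $\lambda_1=d$ and $\lambda_2=e$. Since $e\neq d^2$, no iterate of $f$ is polarized on any model. Since $d\nmid e$, no iterate preserves a fibration, by the product formula for dynamical degrees \cite{dn}.

Preperiodic curves do occur. For $(d,e)=(2,3)$, condition \eqref{eq:hyp} says that $F$ has the shape of a Weierstrass cubic. If $F=y^2+xy-x^3$, then $f(x,x^2)=(x^2,x^4)$, so the parabola $y=x^2$ is invariant and contains infinitely many preperiodic points. When the variables in $F$ are separated there are no such curves.

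\begin{corollary}\label{cor:separated}
Let $p,q\in\Qbar[x]$ have degrees $d$ and $e$, with $d<e<d^2$ and $d\nmid e$. Then every curve in $\AA^2$ contains only finitely many preperiodic points of the map $(x,y)\mapsto(y,p(y)+q(x))$.
\end{corollary}

For polarized maps, statements such as Theorem~\ref{th:main} usually come with a Bogomolov-type strengthening, phrased in terms of the canonical height. Our maps have no ample canonical height, so we state the strengthening in terms of the Weil height $h$ of the iterates.

\begin{theorem}\label{th:bogomolov}
Let $f$ be as in Theorem~\ref{th:main}, and let $C\subseteq\AA^2$ be an irreducible curve over $\Qbar$ which is not preperiodic. Then there is an $\epsilon>0$ such that, for every sufficiently large $n$, the set
\[\left\{z\in C(\Qbar): h(f^n(z))\leq \epsilon\,(e/d)^n\right\}\]
is finite.
\end{theorem}

Here is an outline of the proof. Suppose that $C$ is a counterexample, and let $P_n$ be an equation for $f^n_*C$. Suitable roots of the $P_n$ converge near infinity to an analytic function $\phi$, much as in the construction of a B\"ottcher coordinate. We compare $\log|\phi|$ with its average over the fibres of $f$, on an auxiliary curve $Z_N$ which is the preimage of a vertical line under $f^N$. The curve $Z_N$ has about $d^N$ sheets, and a computation at infinity shows that the difference of the two functions has Dirichlet integral $\gg d^N$. On the other hand, the zeros of $P_n$ on $Z_N$ have small height, and this bounds the same integral by $O(N(d^2/e)^N)$. Since $e>d$, these estimates are incompatible.

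\begin{remark}
Several ingredients have well-known antecedents. The study of a curve through the restriction of a dynamical Green function follows \cite{df, dfr}. Our upper bound is a quantitative form of the variational argument of Szpiro, Ullmo, and Zhang \cite{suz}. On $\PP^1$, estimates of this kind in terms of Dirichlet integrals are due to Favre and Rivera-Letelier \cite{frl}. Plane polynomial maps with several rates of escape were studied by Dinh, Dujardin, and Sibony \cite{dds}.
\end{remark}

\begin{remark}
We do not treat the case $d\mid e$, which includes skew products such as $F=p(y)+(y-p(x))^{e/d}$. Nor do we treat maps with transcendental coefficients.
\end{remark}

\section{Green functions and heights}

Let $k$ be a totally imaginary number field containing the coefficients of $F$, and over which $C$ is defined. For a place $v$ of $k$, let $\CC_v$ be the completion of an algebraic closure of $k_v$, and put $n_v=[k_v:\QQ_v]/[k:\QQ]$. We fix an embedding $\overline{k}\subseteq\CC$. The corresponding place of $k$ is denoted by $\infty$, and is often omitted from the notation. Set
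\[a=c_{0d},\qquad b=c_{e0},\qquad \rho=e/d,\]
so that $1<\rho<d$.

Define polynomials $y_n$ by $y_0=x$, $y_1=y$, and $y_{n+2}=F(y_n,y_{n+1})$, so that $f^n=(y_n,y_{n+1})$. If $x$ has weight $1$ and $y$ has weight $d$, then $ay^d$ is the only term of top weight in $F$, and so $y_n$ has weighted degree $d^n$. As a polynomial in $x$, $F$ has leading term $bx^e$, and so $f$ is finite and flat of degree $e$. For $z=(x,y)$ we write
\[\|z\|_v=\max\{1,|x|_v^d,|y|_v\}.\]

\begin{lemma}\label{lem:estimates}
There are constants $c_v\geq 0$, zero for all but finitely many $v$, and sets $V_v\subseteq\CC_v^2$ with $f(V_v)\subseteq V_v$, such that the following hold for $z=(x,y)\in\CC_v^2$.
\begin{enumerate}
\item[(a)] $\log\|f(z)\|_v\leq\max\{0,\,e\log|x|_v,\,d\log|y|_v\}+c_v\leq d\log\|z\|_v+c_v$.
\item[(b)] $\log\|f(z)\|_v-c_v\geq\rho\left(\log\|z\|_v-c_v\right)$.
\item[(c)] If $z\in V_v$, then $\bigl|\log|F(z)|_v-d\log|y|_v\bigr|\leq c_v$ and $|F(z)|_v\geq|y|_v^\rho>1$. If moreover $v$ is archimedean, then $|y|_v\geq 2$.
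\item[(d)] If $z\notin V_v$, then $\log^+|y|_v\leq\rho\log^+|x|_v+c_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every monomial of $F$ is bounded by $\max\{1,|x|_v^e,|y|_v^d\}$, which gives (a). Next, $x$ is a root of $F(T,y)-F(z)$, in which the coefficient of $T^{e-i}$ is $O(\|f(z)\|_v^{i/e})$. Hence $|x|_v^d\ll\|f(z)\|_v^{1/\rho}$. We also have $|y|_v\leq\|f(z)\|_v^{1/d}\leq\|f(z)\|_v^{1/\rho}$, and (b) follows once $c_v$ is large enough.

For a large constant $R\geq 2$, let
\[V_v=\left\{(x,y):|y|_v>\max\{R^{2d},R|x|_v^\rho\}\right\}.\]
On this set, each monomial of $F$ other than $y^d$ is at most $R^{-1/\rho}|y|_v^d$, so $|F(z)|_v$ lies between $\frac12|ay^d|_v$ and $2|ay^d|_v$. Since $d-\rho\geq 1/d$, we have $|y|_v^{d-\rho}>R^2$, whence $|F(z)|_v>R|y|_v^\rho$. This proves (c) and the invariance of $V_v$, and (d) is immediate. If $v$ is finite, $F$ has $v$-integral coefficients, and $a$ and $b$ are $v$-units, then the same arguments work with $R=1$ and $c_v=0$.
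\end{proof}

If $f^n(z)\notin V_v$, then no earlier point of the orbit lies in $V_v$. By (d) and (a), the numbers $\log^+|y_i(z)|_v$ with $i\leq n+2$ are then $O(\rho^n(\log^+|x|_v+c_v))$, where the implied constant depends only on $d$ and $e$. Together with (c), this gives
\begin{equation}\label{eq:cauchy}
\Bigl|\log^+|y_{n+2}(z)|_v-d\log^+|y_{n+1}(z)|_v\Bigr|\ll
\begin{cases}c_v&\text{if }f^n(z)\in V_v,\\ \rho^n(\log^+|x|_v+c_v)&\text{otherwise.}\end{cases}
\end{equation}
As $\rho<d$, the limit
\[G_v(z)=\lim_{n\to\infty}d^{-n}\log^+|y_n(z)|_v\]
exists uniformly on bounded sets. It is continuous and non-negative, and satisfies
\begin{equation}\label{eq:green}
G_v\circ f=dG_v,\qquad dG_v(z)\leq\log\|z\|_v+c_v.
\end{equation}
Summing over places gives a canonical height, defined as in \cite{jw} by
\[\h(z)=\lim_{n\to\infty}d^{-n}h(y_n(z))\geq 0.\]
It satisfies $\h\circ f=d\h$ and $d\h(x,y)\leq h([1:x^d:y])+O(1)$.

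We now restrict these functions to a curve. Let $Z\subseteq\AA^2$ be a curve which is irreducible over $k$, though perhaps not over $\overline{k}$, and let $X$ be its smooth projective model. The \emph{points at infinity} of $X$ are the poles of $x$ or $y$. Degrees and heights of divisors are always computed as sums over geometric points. The next lemma is an analogue of Ingram's theorem for families of polynomials \cite{ingram}, and we define the divisor as he does.

\begin{lemma}\label{lem:curve}
There is an $n_0$ such that, for $n\geq n_0$, the function $y_n$ has a pole at every point at infinity of $X$, and $y_{n+1}/y_n^d$ takes the value $a$ there. In particular, the $\QQ$-divisor
\[D_Z=d^{-n}y_n^*(\infty)\]
is independent of $n\geq n_0$. The functions $G_v$ define a semipositive adelic metric on $\Ocal(D_Z)$. The resulting metrized bundle $\Lbar_Z$ satisfies $\Lbar_Z^2=0$. Its height function is $\h$ on the affine part of $X$, and is zero at the points at infinity.
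\end{lemma}

\begin{proof}
Fix a point at infinity, and let $r_n=-\ord(y_n)$ there. Since $f$ is finite, $\max\{r_n,r_{n+1}\}>0$ for every $n$. By \eqref{eq:hyp},
\begin{equation}\label{eq:orders}
r_{n+2}=\max\{er_n,dr_{n+1}\}\qquad\text{whenever }er_n\neq dr_{n+1}.
\end{equation}
We cannot have $r_{n+1}=\rho r_n>0$ for all $n$, because the $r_n$ are integers and $\rho$ is not. So \eqref{eq:orders} applies for some $n$. It gives $dr_{n+2}>er_{n+1}$, since $d^2>e$, and from then on the term $ay^d$ dominates $F$ at every step. This proves the first claim.

It follows that $x$ and $y_{n_0}$ are integral over $k[y_{n_0+1}]$ on $Z$, and that the $i$th coefficient of the characteristic polynomial of $y_{n_0}$ has degree at most $i/d$. Hence
\[\log^+|y_{n_0}|_v\leq d^{-1}\log^+|y_{n_0+1}|_v+c_v'\]
on $Z(\CC_v)$, with $c_v'=0$ for almost all $v$. Compare this with Lemma~\ref{lem:estimates}(d), recalling that $\rho<d$. We find that $\log^+|y_{n_0+1}|_v$, and hence $\log^+|x|_v$, is bounded on the set of $z\in Z(\CC_v)$ with $f^{n_0}(z)\notin V_v$, and that the bound is zero for almost all $v$. By \eqref{eq:cauchy}, the sequence $d^{-n}\log^+|y_n|_v$, for $n>n_0$, converges uniformly on all of $Z(\CC_v)$, and is constant for almost all $v$.

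Thus $\Lbar_Z$ is the uniform limit of the bundles $d^{-n}y_n^*\overline{\Ocal(1)}$, where $\overline{\Ocal(1)}$ carries the Weil metric on $\PP^1$. Each of these is semipositive, has self-intersection zero, and has height function $d^{-n}h\circ y_n$.
\end{proof}

We write $\mu_{Z,v}$ for the curvature measure of $\Lbar_Z$ on the Berkovich curve $X_v^{\mathrm{an}}$ (see \cite{cl}). It is positive, of mass $\deg D_Z$. We normalize $dd^c$ so that $dd^c\log|t|$ is the unit mass at $t=0$. On the affine part of $X(\CC)$ we then have $\mu_{Z,\infty}=dd^cG$. For a smooth real function $\chi$ on $X(\CC)$, put
\[\Dcal(\chi)=-\int\chi\,dd^c\chi=\frac{1}{2\pi}\int|\nabla\chi|^2,\]
and for $z\in X(\overline{k})$, let $\overline{\chi}(z)$ be the mean of $\chi$ over the conjugates of $z$ over $k$.

We need two facts from arithmetic intersection theory. Intersection numbers are normalized by dividing by $[k:\QQ]$.

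\begin{theorem}\label{th:arakelov}
Let $\Lbar$ be an ample $\QQ$-line bundle on $X$ with a semipositive adelic metric, and with curvature measures $\mu_v$.
\begin{enumerate}
\item[(a)] If $\Mbar$ is a line bundle with a semipositive adelic metric, and $s$ is a non-zero rational section of $M$, then
\[\Lbar\cdot\Mbar=h_{\Lbar}(\dv s)-\sum_vn_v\int\log\|s\|_v\,d\mu_v.\]
\item[(b)] If $\chi$ is a smooth real function on $X(\CC)$ and $\epsilon>0$, then all but finitely many $z\in X(\overline{k})$ satisfy
\[h_{\Lbar}(z)+n_\infty\overline{\chi}(z)\geq\frac{\Lbar^2+2n_\infty\int\chi\,d\mu_\infty-n_\infty\Dcal(\chi)}{2\deg L}-\epsilon.\]
\end{enumerate}
\end{theorem}

Part (a) is due to Chambert-Loir and Thuillier \cite{clt}. In part (b), the numerator is the self-intersection of $\Lbar$ after its metric at $\infty$ has been multiplied by $\exp(-\chi)$. The assertion is therefore Zhang's inequality \cite[Theorem~1.10]{zhang}, which on curves requires no positivity of the curvature, by a result of Autissier \cite[\S3.3]{autissier}; see also \cite{cl}. If $X$ is not geometrically irreducible, one applies these results over its field of constants, and the formulas are unchanged.

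Finally, we call the geometrically irreducible curve $C$ \emph{confined} if
\[\log\|f^n\|_v\leq c_v\quad\text{on }\Supp(\mu_{C,v}),\qquad\text{for all $v$ and all $n\geq 0$.}\]
Most of our work goes into showing that a confined curve is preperiodic.

\section{Analysis near infinity}

In this section $C$ is a confined curve, with smooth projective model $X$, and $n_0$ is given by Lemma~\ref{lem:curve}. We work at the place $\infty$, and write $c=c_\infty$.

\begin{lemma}\label{lem:location}
There is a constant $B$ such that, for all $n\geq n_0$, every complex point $(x,y)$ of $f^n(C)$ satisfies
\[|x|\leq r(y),\qquad\text{where }r(y)=B\max\{1,|y|\}^{1/d}.\]
\end{lemma}

\begin{proof}
The function $\log|y_n|-d^nG$ extends across the points at infinity, and is subharmonic on $X(\CC)\setminus\Supp(\mu_{C,\infty})$. It is at most $c$ on the support, and hence everywhere, by the maximum principle. In other words, $\log|x|\leq G(z)+c$ for all $z=(x,y)$ on $f^n(C)$. Applying \eqref{eq:green} to $f(z)$, and then Lemma~\ref{lem:estimates}(a), we obtain
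\[\log|x|\leq d^{-2}\log\|f(z)\|+2c\leq\max\left\{0,\ \frac{e}{d^2}\log|x|,\ \frac1d\log|y|\right\}+3c.\]
The lemma follows, since $e<d^2$.
\end{proof}

For $n\geq n_0$, let $\delta_n=d^{n+1}\deg D_C$, which is the degree of $y_{n+1}$ on $X$. Set
\[P_n(x,y)=\prod_{\substack{t\in X\\ y_{n+1}(t)=y}}\bigl(x-y_n(t)\bigr)\in k[x,y],\]
where the points $t$ are taken with multiplicity. This is an equation for the cycle $f^n_*C$. It is monic of degree $\delta_n$ in $x$, and the coefficient of $x^{\delta_n-i}$ has degree at most $i/d$ in $y$. By Lemma~\ref{lem:location}, on the region
\[W=\{(x,y)\in\CC^2:|x|>2r(y)\}\]
there is a holomorphic $\delta_n$th root $\phi_n$ of $P_n$ which is asymptotic to $x$ as $x\to\infty$.

\begin{lemma}\label{lem:bottcher}
There is an infinite set $\Ncal$ of integers along which $\phi_n$ converges, locally uniformly on $W$, to a holomorphic function $\phi$. It satisfies $|\phi(x,y)-x|\leq 2r(y)$. Moreover,
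\begin{equation}\label{eq:rescale}
\lim_{\tau\to\infty}\tau^{-1}\phi(\tau s,a\tau^d)=\phi_0(s),\qquad\text{where }\phi_0(s)=s(1-s^{-d})^{1/d},
\end{equation}
locally uniformly for $|s|$ sufficiently large.
\end{lemma}

\begin{proof}
Let $m_{j,n}(y)$ be the mean of the $j$th powers of the roots of $P_n(\cdot,y)$. Then
\[\phi_n(x,y)=x\exp\Biggl(-\sum_{j\geq 1}\frac{m_{j,n}(y)}{jx^j}\Biggr).\]
Each $m_{j,n}$ is a polynomial of degree at most $j/d$, with $|m_{j,n}(y)|\leq r(y)^j$. A diagonal argument gives a set $\Ncal$ along which $m_{j,n}$ converges, for every $j$, to a polynomial $m_j$ with the same bounds. This yields the convergence of $\phi_n$, and the estimate
\[|\phi(x,y)-x|\leq|x|\left(\frac{1}{1-r(y)/|x|}-1\right)\leq 2r(y).\]
By Lemma~\ref{lem:curve}, every root $x$ of $P_n(\cdot,y)$ satisfies $x^d\sim y/a$ as $y\to\infty$. So when $d\mid j$, the leading term of $m_{j,n}$, and hence of $m_j$, is $(y/a)^{j/d}$. It follows that $\tau^{-j}m_j(a\tau^d)$ tends to $1$ if $d\mid j$, and to $0$ otherwise. Dominated convergence gives \eqref{eq:rescale}.
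\end{proof}

We next compare the values of $\phi$ on a fibre of $f$. For large $R$, let
\[A=\left\{(x,y)\in\CC^2:|y|\geq R\ \text{ and }\ \log|F(x,y)|\leq\rho\log|y|+c\right\}.\]
This set is a union of fibres of $f$, and its slices $A_y$, for fixed $y$, are compact. As $y\to\infty$ in $A$ we have $F(x,y)/y^d\to 0$. Hence $x/y^{d/e}$ approaches the set of roots of
\[F_0(s)=\sum_{di+ej=de}c_{ij}s^i=bs^e+\cdots+a,\]
none of which is zero. Thus $|x|\asymp|y|^{d/e}$, and $r(y)/|x|\to 0$ because $d/e>1/d$. For large $R$ we may therefore define a holomorphic function on a neighbourhood of $A$ by
\[\Phi(x,y)=\frac{\phi(x,y)^e}{\prod_{x'}\phi(x',y)},\]
where $x'$ runs over the $e$ solutions of $F(x',y)=F(x,y)$, with multiplicity. As $y\to\infty$ in $A$, we have $\phi(x,y)/x\to 1$ and $\prod x'\sim(-1)^eay^d/b$. So
\begin{equation}\label{eq:limit values}
\dist(\Phi(x,y),\Sigma)\longrightarrow 0\qquad\text{uniformly as $y\to\infty$ in $A$,}
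\end{equation}
where $\Sigma$ is the finite set $\{(-1)^ebs^e/a:F_0(s)=0\}\subseteq\CC^*$. In particular, $\log|\Phi|$ is bounded on $A$.

The next lemma shows that $\Phi$ is not simply equal to its limiting values.

\begin{lemma}\label{lem:separation}
If $R$ is large enough, then for each $y$ with $|y|\geq R$, there are only finitely many fibres of $F(\cdot,y)$ in $A_y$ at all of whose points $\Phi$ takes values in $\Sigma$.
\end{lemma}

\begin{proof}
Suppose that there are infinitely many such fibres, for some large $y$, and write $\phi_y=\phi(\cdot,y)$. Since $|\phi_y(x)-x|\leq 2r(y)$, there is an absolute constant $B_1$ such that $\phi_y$ is injective on $|x|>B_1r(y)$, with image containing $|x|>2B_1r(y)$.

All but finitely many of our fibres consist of distinct points $x_1,\dots,x_e$. We have
\[\bigl(\phi_y(x_i)/\phi_y(x_1)\bigr)^e=\Phi(x_i,y)/\Phi(x_1,y),\]
so the ratios $\phi_y(x_i)/\phi_y(x_1)$ lie in a finite subset of $\CC^*$ which does not depend on $y$. Hence there are $\zeta_1,\dots,\zeta_e$ in this set such that $\phi_y(x_i)=\zeta_i\phi_y(x_1)$ for infinitely many fibres. The $\zeta_i$ are distinct, by injectivity.

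The maps $\gamma_i(x)=\phi_y^{-1}(\zeta_i\phi_y(x))$ are holomorphic on a region $|x|>B_2r(y)$, with $B_2$ independent of $y$. For large $y$ this region contains the compact set $A_y$. The equation $F(\gamma_i(x),y)=F(x,y)$ holds at infinitely many points of $A_y$, and so it holds identically. Letting $x\to\infty$ shows that the $\zeta_i$ are exactly the $e$th roots of unity, and we have
\begin{equation}\label{eq:factor}
F(T,y)-F(x,y)=b\prod_{i=1}^e\bigl(T-\gamma_i(x)\bigr)\qquad\text{for }|x|>B_2r(y).
\end{equation}

Now assume that this happens for a sequence of values $y=a\tau^d$ tending to infinity. Substitute $T=\tau S$ and $x=\tau s$ in \eqref{eq:factor}, and divide by $b\tau^e$. By \eqref{eq:rescale}, the right-hand side converges, for large $|s|$, to
\[\prod_{\zeta^e=1}\Bigl(S-\phi_0^{-1}\bigl(\zeta\phi_0(s)\bigr)\Bigr).\]
The left-hand side has the form $H_\tau(S)-H_\tau(s)$, with $H_\tau$ monic of degree $e$. We may normalize $H_\tau$ to vanish at a fixed large $s_0$, and then $H_\tau$ converges to a monic polynomial $H$ of degree $e$. Taking $\zeta$ to be a primitive $e$th root of unity, we conclude that $H(S)=H(s)$ along an analytic branch of the curve
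\[S^d-1=\zeta^d(s^d-1).\]
Since $e>d$, we have $\zeta^d\neq 1$. The projective closure of this curve is therefore smooth, and so irreducible, and $H(S)=H(s)$ on the whole curve. But the curve is stable under $s\mapsto\omega s$, for $\omega$ a primitive $d$th root of unity. Hence $H(\omega s)=H(s)$, and $d$ divides $\deg H=e$, contrary to \eqref{eq:hyp}.
\end{proof}

From now on $R$ is fixed so that Lemma~\ref{lem:separation} holds and $\log R>c$.

\begin{lemma}\label{lem:lower}
Let $\xi_N$ be complex numbers with $\log^+|\xi_N|=O(N)$, and suppose that $\xi_N$ is not a critical value of $y_N$. Let $Z_N$ be the curve $y_N=\xi_N$. Then $Z_N\cap\{|y|\geq R\}\subseteq A$ for large $N$, and
\[\liminf_{N\to\infty}\ d^{-N}\int_{Z_N\cap\{|y|>R\}}\bigl|\nabla\log|\Phi|\bigr|^2>0.\]
\end{lemma}

\begin{proof}
If $f(z)\in V_\infty$, then $\log|y_N(z)|\geq\rho^{N-2}\log 2$ by Lemma~\ref{lem:estimates}(c). For large $N$ this is impossible on $Z_N$, and Lemma~\ref{lem:estimates}(d) gives the first claim.

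Fix $y$ with $|y|=R$. For any $x$, Lemma~\ref{lem:estimates}(b) gives $\log\|f^N(x,y)\|\gg\rho^N$. By parts (c) and (d) of that lemma, $\log^+|y_{N+1}|\leq d\log^+|y_N|+c$ for all but at most one $N$. So $\log|y_N(x,y)|\gg\rho^N$ for large $N$. It follows that the subharmonic functions
\[x\longmapsto d^{-N}\log|y_N(x,y)-\xi_N|\]
converge pointwise to $G(x,y)$. They are locally uniformly bounded above, so they also converge in $L^1_{\mathrm{loc}}$. Thus the measures which give mass $d^{-N}$ to each root of $y_N(\cdot,y)=\xi_N$ converge weakly to $\nu_y=dd^cG(\cdot,y)$. For large $N$ they are all supported in $A_y$.

The measure $\nu_y$ has no atoms, since $G\geq 0$. It is non-zero, since $G(\cdot,y)$ is non-negative and unbounded. It is the pull-back of a measure under $F(\cdot,y)$, since $dG(x,y)=G(y,F(x,y))$. By Lemma~\ref{lem:separation}, then, the set where $\Phi\notin\Sigma$ has positive $\nu_y$-measure. As $\nu_y$ depends continuously on $y$, there exist $\eta>0$ and a set $\Theta$ of angles, of positive Lebesgue measure, such that
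\[\nu_y\bigl(\{x\in A_y:\dist(\Phi(x,y),\Sigma)>2\eta\}\bigr)>\eta\qquad\text{for }|y|=R,\ \arg y\in\Theta.\]
Using \eqref{eq:limit values}, choose $R'>R$ such that $\dist(\Phi,\Sigma)<\eta$ on $A\cap\{|y|=R'\}$.

Discard from $\Theta$ the countably many arguments of branch points of the projections $y:Z_N\to\CC$. For each remaining angle, the radial segment from $|y|=R$ to $|y|=R'$ lifts to disjoint arcs in $Z_N$. Once $N$ is large, at least $\eta d^N$ of these arcs begin at a point where $\dist(\Phi,\Sigma)>2\eta$. Along each such arc $\Phi$ changes by at least $\eta$, so the Cauchy--Schwarz inequality gives
\[\int_R^{R'}\left|\frac{d\Phi}{dy}\right|^2|y|\,d|y|\geq\frac{\eta^2}{\log(R'/R)}.\]
On $Z_N$ we have $\bigl|\nabla\log|\Phi|\bigr|=|d\Phi/dy|/|\Phi|$, and $|\Phi|$ is bounded. Summing over the arcs, integrating over $\Theta$, and applying Fatou's lemma completes the proof.
\end{proof}

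\section{Proof of Theorem~\ref{th:bogomolov}}

We keep the notation of the previous section, and first choose the curves $Z_N$. Suppose that $N\geq 2$, and that $\xi\in k$ is not a critical value of $y_N$. Then the curves $Z=\{y_N=\xi\}$ and $Z'=\{y_{N-1}=\xi\}$ are smooth, and $f:Z\to Z'$ is finite and flat of degree $e$. If $C$ is not preperiodic, then the curves $f^n(C)$ are distinct, and so for large $n$ none of them is a component of $Z$. We may then define effective $k$-rational $\QQ$-divisors on $Z$ by
\[E_n=\delta_n^{-1}\dv(P_n|_Z),\qquad E_n'=e^{-1}f^*f_*E_n.\]

\begin{lemma}\label{lem:divisors}
Suppose that $C$ is confined and not preperiodic. For each $N\geq 2$ there exist an integer $1\leq\xi_N\leq 2d^{2N}$, which is not a critical value of $y_N$, and an infinite set $\Ncal_N\subseteq\Ncal$, such that the following hold on $Z_N=\{y_N=\xi_N\}$ for $n\in\Ncal_N$.
\begin{enumerate}
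\item[(a)] On each component $Y$ of $Z_N$, both $E_n$ and $E_n'$ have degree $(d/\rho)^N\deg D_Y$.
\item[(b)] $\h(E_n)=\h(E_n')\leq B_3N$, where $B_3$ is independent of $N$ and $n$.
\item[(c)] For any fixed finite subset of $Z_N$, the mass which $E_n$ or $E_n'$ gives to it is at most $1+o(1)$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $y_N$ has degree at most $d^N$, so by B\'ezout's theorem it has at most $d^{2N}$ critical values. This leaves at least $d^{2N}$ candidates for $\xi_N$. The function $y_{N+n}$ has degree $d^{N-1}\delta_n$ on $X$, and by the Riemann--Hurwitz formula its total ramification is at most $3d^{N-1}\delta_n$ for large $n$. Hence some candidate $\xi=\xi_N$ satisfies
\begin{equation}\label{eq:ramification}
\sum_{\substack{t\in X\\ y_{N+n}(t)=\xi}}\bigl(\ord_t(y_{N+n}-\xi)-1\bigr)\leq\delta_n
\end{equation}
for all $n$ in an infinite set $\Ncal_N\subseteq\Ncal$.

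To prove (a), consider a point at infinity of $Y$, and let $r_i=-\ord(y_i)$ there. We have $r_N=0$, and so $r_{N-1}>0$. By \eqref{eq:orders}, the conditions $r_{i+1}>0$ and $r_{i+2}<dr_{i+1}$ force $r_{i+1}=\rho r_i$. Since $\rho<d$, descending induction gives $r_i=\rho^ir_0$ for $i\leq N-1$. In the other direction, \eqref{eq:orders} gives $r_{N+1}=er_{N-1}$, and $r_{i+1}=dr_i$ for $i\geq N+1$. Therefore
\[y^*(\infty)=\rho\,x^*(\infty),\qquad D_Y=(\rho/d)^N\,x^*(\infty).\]
The term $x^{\delta_n}$ dominates $P_n$ at each point at infinity, again because $\rho<d$. So the polar divisor of $P_n$ is $\delta_nx^*(\infty)$, which proves (a) for $E_n$. The function $y$ is pulled back from $Z'$, so $f^*f_*$ multiplies this polar divisor by $e$. This proves (a) for $E_n'$.

By the projection formula, the mass of $E_n$ at a point $z\in Z_N$ is
\begin{equation}\label{eq:mass}
\delta_n^{-1}\sum_{\substack{t\in X\\ f^n(t)=z}}\ord_t(y_{N+n}-\xi).
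\end{equation}
Apply Theorem~\ref{th:arakelov}(a) on $X$, with $\Mbar$ trivial and $s=y_{N+n}-\xi$. The poles of $s$ have height zero, and $\h\circ f^n=d^n\h$, so
\[\h(E_n)=\frac{d^n}{\delta_n}\sum_vn_v\int\log|y_{N+n}-\xi|_v\,d\mu_{C,v}\leq\frac1d\Bigl(\sum_vn_vc_v+\log(1+\xi)\Bigr).\]
The inequality holds because $C$ is confined. Since $\h$ is constant on the fibres of $f$, we have $\h(E_n')=\h(E_n)$, and (b) follows.

The mass of $E_n'$ on a finite set $S$ is at most the mass of $E_n$ on $f^{-1}(f(S))$. In view of \eqref{eq:ramification} and \eqref{eq:mass}, part (c) will follow if we show that, for each fixed $z$,
\[\#\{t\in X:f^n(t)=z\}=o(\delta_n).\]
Fix $j\geq 1$. The set $f^{-j}(z)$ has at most $e^j$ points, so some non-zero polynomial $Q$ of degree at most $2e^{j/2}$ vanishes on it. The curves $f^n(C)$ are distinct, so for large $n$ the function $Q\circ f^{n-j}$ is not identically zero on $X$. It vanishes at every $t$ with $f^n(t)=z$, and its degree is at most
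\[2e^{j/2}\delta_{n-j}=2(\sqrt{e}/d)^j\delta_n.\]
Since $\sqrt{e}<d$ and $j$ is arbitrary, we are done.
\end{proof}

\begin{lemma}\label{lem:main}
A confined curve is preperiodic.
\end{lemma}

\begin{proof}
Suppose that $C$ is confined and not preperiodic, and take $\xi_N$ and $\Ncal_N$ as in Lemma~\ref{lem:divisors}. Fix a large $N$, and put $\kappa=(d/\rho)^N$. Let $\mathcal{S}$ be the compact Riemann surface, possibly disconnected, obtained by completing $Z_N(\CC)$. Let $\mu$ be the sum of the measures $\mu_{Y,\infty}$ over the components $Y$ of $Z_N$ over $k$. We regard $E_n$ and $E_n'$ as measures on $\mathcal{S}$.

Consider the functions
\[u_n(x,y)=\frac{1}{\delta_n}\Bigl(\log|P_n(x,y)|-\frac1e\sum_{x'}\log|P_n(x',y)|\Bigr)\]
on $\mathcal{S}$, with $x'$ as in the definition of $\Phi$. The poles at infinity cancel, as we saw in the proof of Lemma~\ref{lem:divisors}(a), so $dd^cu_n=E_n-E_n'$. These signed measures have bounded total variation. On the open set $\Omega=Z_N\cap\{|y|>R\}$, which meets every component of $\mathcal{S}$, the $u_n$ converge locally uniformly to $e^{-1}\log|\Phi|$. After shrinking $\Ncal_N$, we may thus assume that $u_n\to u$ in $L^1(\mathcal{S})$, where
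\[u=e^{-1}\log|\Phi|\qquad\text{on }\Omega.\]

Let $\chi$ be a smooth real function on $\mathcal{S}$, and let $E$ be $E_n$ or $E_n'$. Apply Theorem~\ref{th:arakelov}(b) to each $\Lbar_Y$, recalling that $\Lbar_Y^2=0$, and sum over the points of $E$ with their masses. The finitely many exceptional points do not depend on $n$. At each of them the inequality fails by at most $2n_\infty\sup|\chi|$, because $\h\geq 0$. Lemma~\ref{lem:divisors} therefore gives
\[\frac{B_3N}{n_\infty}+\int\chi\,dE\geq\kappa\Bigl(\int\chi\,d\mu-\frac12\Dcal(\chi)\Bigr)-2\sup|\chi|-o(1)\]
as $n\to\infty$ in $\Ncal_N$. We use this for $E_n$ with $\chi/(2\kappa)$ in place of $\chi$, and for $E_n'$ with $-\chi/(2\kappa)$. Adding the two inequalities removes $\mu$. Multiplying by $2\kappa$ and letting $n\to\infty$, we obtain
\begin{equation}\label{eq:dual}
-\int u\,dd^c\chi\leq\frac{4B_3N\kappa}{n_\infty}+\frac12\Dcal(\chi)+4\sup|\chi|
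\end{equation}
for every smooth $\chi$.

We would like to take $\chi$ to be a truncation of $u$, and we smooth it first. Since $\log|\Phi|$ is bounded on $A$, there is a bounded smooth function $\theta:\RR\to\RR$, independent of $N$, with $0\leq\theta'\leq 1$ everywhere and $\theta'=1$ on a neighbourhood of the values of $e^{-1}\log|\Phi|$ on $A$. Let $H_s$, for $s>0$, be the heat semigroup of a smooth conformal metric on $\mathcal{S}$. It is self-adjoint, it commutes with the Laplacian, and it increases neither the supremum norm nor $\Dcal$. Put
\[w_s=H_su,\qquad\chi=H_s\bigl(\theta(w_s)\bigr),\qquad I_s=\frac{1}{2\pi}\int_{\mathcal{S}}\theta'(w_s)|\nabla w_s|^2.\]
Then
\[-\int u\,dd^c\chi=-\int w_s\,dd^c\theta(w_s)=I_s,\qquad\Dcal(\chi)\leq\Dcal(\theta(w_s))\leq I_s,\]
and so \eqref{eq:dual} yields
\[I_s\leq\frac{8B_3N\kappa}{n_\infty}+8\sup|\theta|.\]
Since $u$ is smooth on $\Omega$, we have $w_s\to u$ in $C^1$ on compact subsets of $\Omega$ as $s\to 0$. By Fatou's lemma,
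\[\int_{Z_N\cap\{|y|>R\}}\bigl|\nabla\log|\Phi|\bigr|^2\ll N(d/\rho)^N,\]
with an implied constant independent of $N$. As $\rho>1$, this contradicts Lemma~\ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bogomolov}]
By Lemma~\ref{lem:main}, the curve $C$ is not confined. So there exist a place $v$, an integer $m$, and an $\eta>0$ such that $\log\|f^m\|_v\geq c_v+\eta$ on a set of positive $\mu_{C,v}$-measure. Lemma~\ref{lem:estimates}(b) extends by continuity to Berkovich points, and shows that $\log\|f^n\|_v\geq\eta\rho^{n-m}$ on that set, for $n\geq m$.

For $n\geq n_0$, let $\Mbar_n$ be the pull-back of $\Ocal(1)$, with its Weil metric, under
\[[1:y_n^d:y_{n+1}]:X\longrightarrow\PP^2.\]
Then $\Mbar_n$ is semipositive and $\Mbar_n^2\geq 0$. The first coordinate is a section with divisor $d^{n+1}D_C$, which has height zero for $\Lbar_C$. By Theorem~\ref{th:arakelov}(a), and since every integrand is non-negative,
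\[\Lbar_C\cdot\Mbar_n=\sum_wn_w\int\log\|f^n\|_w\,d\mu_{C,w}\gg\rho^n.\]

Now apply Theorem~\ref{th:arakelov}(b), with $\chi=0$, to $d^{n+1}\Lbar_C+\Mbar_n$. This bundle has degree $2d^{n+1}\deg D_C$, and self-intersection at least $2d^{n+1}\Lbar_C\cdot\Mbar_n$. So all but finitely many $z\in C(\Qbar)$ satisfy
\[d^{n+1}\h(z)+h_{\Mbar_n}(z)\geq\frac{\Lbar_C\cdot\Mbar_n}{2\deg D_C}-1.\]
We have $d^{n+1}\h(z)=d\h(f^n(z))\leq h_{\Mbar_n}(z)+O(1)$, with a constant independent of $n$ and $z$, and $h_{\Mbar_n}(z)\leq d\,h(f^n(z))$. Hence there is an $\epsilon>0$ such that, for every large $n$, all but finitely many $z\in C(\Qbar)$ satisfy $h(f^n(z))>\epsilon\rho^n$.
\end{proof}

\section{Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:separated}}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lem:estimates}(b), a point with $\log\|z\|_v>c_v$ has an unbounded orbit. So every preperiodic point, along with its conjugates over $k$, satisfies $\log\|z\|_v\leq c_v$ at every place, and has height at most $\sum_vn_vc_v$. The iterates of a preperiodic point obey the same bound. If $C$ contains infinitely many preperiodic points, then for any $\epsilon>0$ the set in Theorem~\ref{th:bogomolov} is infinite for all large $n$. Hence $C$ is preperiodic.
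\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:separated}]
The polynomial $F=p(y)+q(x)$ satisfies \eqref{eq:hyp}, so by Theorem~\ref{th:main} it suffices to show that $f$ has no periodic curve. Suppose that $f^m(C)=C$. The induced endomorphism of $X$ maps the finite set of points at infinity to itself. After replacing $m$ by a multiple, we may assume that it fixes one of these points, $\beta$, with ramification index $\ell$. If $r_n=-\ord_\beta(y_n)$, then $r_{n+m}=\ell r_n$ for all $n\geq 0$. By Lemma~\ref{lem:curve}, we have $\ell=d^m$, and $r_n>0$ for every $n$.

Let $K_n$ be the completion of the function field of $f^n(C)$ over $\Qbar$ at the place below $\beta$. Then $\ell=\prod_{n=0}^{m-1}[K_n:K_{n+1}]$. The field $K_n$ is generated over $K_{n+1}$ by $y_n$, which has a pole and satisfies
\[q(y_n)=y_{n+2}-p(y_{n+1})\in K_{n+1}.\]
Since $q$ has degree $e$, the element $y_n$ is a Laurent series in an $e$th root of $1/q(y_n)$. So $K_n$ lies in the extension of $K_{n+1}$ obtained by adjoining this root, and $[K_n:K_{n+1}]$ divides $e$. It follows that $d^m\mid e^m$, contradicting $d\nmid e$.
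\end{proof}

\end{document}
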